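\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}

\newcommand*\bQ{\mathbb{Q}}
\newcommand*\bZ{\mathbb{Z}}
\newcommand*\bR{\mathbb{R}}
\newcommand*\OK{\mathcal{O}_K}
\newcommand*\mdiag{m_{\mathrm{diag}}}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\vol{vol}
\newcommand*\defined[1]{\textsl{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand\theenumi{\alph{enumi}}

\begin{document}

\title{Square classes of indecomposable integers in fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a totally real number field of degree $d$.
We prove that the generators of the additive semigroup $\OK^+$ (the indecomposable integers) meet at least $\exp(d^{1-o(1)})$ square classes, with no assumption on the discriminant, class number, or units of $K$.
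Consequently, every universal diagonal quadratic form over $K$ has at least this many variables, and every universality criterion set has at least this many elements.
The exponent $1$ is best possible for square classes and for diagonal forms: when the root discriminant is bounded, both numbers lie between two exponential functions of~$d$.
\end{abstract}

\maketitle

\section{Introduction}

The totally positive integers of a totally real number field $K$ form an additive semigroup $\OK^+$.
It is generated by its \defined{indecomposable elements}, those that are not sums of two totally positive integers.
In 1945, Siegel~\cite{Si} proved that every element of $\OK^+$ is a sum of integral squares only when $K$ is $\bQ$ or $\bQ(\sqrt5)$.
Let $r(K)$ be the number of classes in $K^\times/K^{\times2}$ that contain an indecomposable.
Then Siegel's theorem says exactly that $r(K)\geq2$ for all other fields.

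For real quadratic fields, continued fractions describe both the indecomposables (Dress and Scharlau~\cite{DS}) and the relations between them (Hejda and Kala~\cite{HK}).
In higher degree, Kala and Yatsyna~\cite{KY} bounded the norms of indecomposables by the discriminant, and Kala and Roy~\cite{KR} showed that $\OK^+$ determines $K$, which answered a question from~\cite{HK}.
As stressed in~\cite{KR}, however, little is known about the generators themselves when the degree is large.
Even excluding two prescribed square classes takes work: in their recent proof of Kitaoka's conjecture, Kala, Kominers, Oller, and Yatsyna~\cite{KKOY} needed to determine the fields in which every indecomposable has the form $x^2$ or $x^2/2$.

In this article we determine how fast $r(K)$ has to grow with the degree $d$, up to a logarithmic factor in the exponent.
We show in Theorem~\ref{thm:main} that there is an absolute constant $c>0$ such that
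\[
	r(K)\geq\exp\biggl(\frac{cd}{(\log d)^{19}}\biggr)
	\qquad\text{and}\qquad
	r(K)\geq\exp\biggl(\frac{cd}{(\log\rho)^{3}}\biggr)
\]
for \emph{every} totally real field of degree $d\geq3$ and root discriminant $\rho$.
In the other direction, $r(K)\leq(4\rho^2)^d$.
Thus $\log r(K)$ has the exact order of magnitude $d$ in every infinite class field tower, and the power of $d$ in the first bound cannot be raised.

The main application concerns universal quadratic forms, i.e., totally positive forms that represent all of $\OK^+$.
Let $\mdiag(K)$ be the least number of variables of a universal diagonal form.
Over real quadratic fields it was estimated by Blomer and Kala~\cite{BK}, and Kim~\cite{Ki} showed that it is at most $8$ for infinitely many of them.
In every degree $d\geq2$ there are special fields over which all universal forms have large rank~\cite{Ya} (see~\cite{Ka} for earlier results).
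But the published lower bounds that apply to all fields of large degree are, as far as we know, small constants, such as $\mdiag(K)\geq4$ from~\cite{KKOY}.
In Theorem~\ref{thm:diag} we obtain $\mdiag(K)\geq\exp(d^{1-o(1)})$ for all $K$, again with the optimal exponent.
In Corollary~\ref{cor:crit} we deduce the same lower bound for the length of any analogue of the $15$- or $290$-Theorem over $K$, and a bound on the degree in the lifting problem for diagonal forms.

The proof produces new indecomposables from old ones.
If $az^2$ and $az'^2$ have nearly minimal (weighted) trace and $z,z'$ are slightly correlated, then $a(z^2-zz'+z'^2)$ has less than twice the minimal trace, and so it is indecomposable.
Elements of this shape, with $z'=1$, also appear in~\cite[Section~3]{KKOY}, where the argument is modelled on Siegel's.
Our key observation is that in large degree one can have about $e^{sd}$ elements within a factor $1+s$ of the minimum, while so many vectors in $\bR^d$ must have correlations of size almost $\sqrt s$, which exceeds $s$.
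The determinant method of Bombieri and Pila~\cite{BP}, made uniform in $d$, then shows that the resulting indecomposables lie in many square classes.
To find the nearly minimal elements independently of the discriminant, we use two tools familiar from work on Minkowski's conjecture: stable lattices in diagonal orbits~\cite{SW} and the reverse Minkowski theorem~\cite{RS}.
Fields of extremely large discriminant need a different argument, given in Section~\ref{sec:large}.

Note that we do not bound the rank of non-diagonal universal forms, since a single binary form represents infinitely many square classes.
We also do not know whether the factor $(\log d)^{19}$ can be removed in general, and we have not optimized its exponent.

\section{Preliminaries}\label{sec:prelim}

We fix a totally real number field $K$ of degree $d\geq2$ and discriminant $\Delta$, and write $r=r(K)$ and $\rho=\Delta^{1/d}$.
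Minkowski's bound gives $\rho\geq2$.
All implied constants are absolute, and ``$d$ is large'' means that $d$ exceeds an absolute constant.

Using the real embeddings, we view $K$ as a subset of $\bR^d$.
Products, absolute values, and other functions of vectors $x=(x_\sigma)\in\bR^d$ are taken coordinatewise.
We write $x\succ0$ if all $x_\sigma>0$, and put
\[
	\tr(x)=\frac1d\sum_\sigma x_\sigma,\qquad
	N(x)=\prod_\sigma x_\sigma,\qquad
	\|x\|=\max_\sigma|x_\sigma|,\qquad
	\|x\|_2^2=\sum_\sigma x_\sigma^2 .
\]
A \defined{weight} is a vector $\delta\succ0$ in $\bR^d$.
We call $\tr(\delta\alpha)$ the \defined{$\delta$-trace} of $\alpha$, and denote its minimum over $\alpha\in\OK^+$ by $\tau(\delta)$.
The signatures of units form a subgroup $\Gamma\subset\{\pm1\}^d$, whose index we denote by $2^k$.
We will use the following standard facts.
\begin{itemize}
\item Every $\alpha\in\OK^+$ is a sum of indecomposables, and $\alpha$ is indecomposable if $\tr(\delta\alpha)<2\tau(\delta)$.
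\item Totally positive units are indecomposable and fill $2^k$ square classes. Hence $2^k\leq r$.
\item We have $\tau(\delta)\leq\rho N(\delta)^{1/d}$. Indeed, if $N(\delta)=1$, then Minkowski's theorem gives $0\neq z\in\OK$ with $\|\delta z^2\|\leq\rho$.
\item If $a,z,z'\in K$ and $az^2,az'^2\in\OK$, then $azz'\in\OK$, because its square is integral.
\end{itemize}
Put $\Phi(z,z')=z^2-zz'+z'^2$.
By the last fact, if $az^2,az'^2\in\OK^+$, then $a\Phi(z,z')\in\OK^+$, and also $a(z-z')^2\in\OK^+$ unless $z=z'$.

\begin{lemma}\label{lem:packing}
For every weight $\delta$ and $\lambda\geq1$, at most $\bigl(r(3\lambda)^d\bigr)^\lambda$ elements $\alpha\in\OK^+$ satisfy $\tr(\delta\alpha)\leq\lambda\tau(\delta)$.
\end{lemma}

\begin{proof}
Fix $a\in\OK^+$.
In the Euclidean norm $\tr(\delta az^2)^{1/2}$, the elements $z\in K$ with $az^2\in\OK$ have mutual distances at least $\tau(\delta)^{1/2}$.
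By comparing volumes, at most $(2\sqrt\lambda+1)^d\leq(3\lambda)^d$ of them, including $0$, satisfy $\tr(\delta az^2)\leq\lambda\tau(\delta)$.
So fewer than $r(3\lambda)^d$ indecomposables have $\delta$-trace at most $\lambda\tau(\delta)$, and each $\alpha$ in the statement is a sum of at most $\lambda$ of them.
\end{proof}

A lattice $\Lambda\subset\bR^d$ of covolume $1$ is \defined{stable} if each of its sublattices has covolume at least $1$ in its real span.
The dual of a stable lattice is stable.
We need two results about such lattices.
\begin{itemize}
\item Shapira and Weiss~\cite{SW} proved that the closure of the orbit of any lattice of covolume $1$ under positive diagonal matrices of determinant $1$ contains a stable lattice. The orbit of $\rho^{-1/2}\OK$ is compact by Dirichlet's unit theorem, and so $\delta\OK$ is stable for some weight $\delta$.
\item Regev and Stephens-Davidowitz~\cite{RS} proved that every stable lattice $\Lambda\subset\bR^d$ satisfies
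\begin{equation}\label{eq:RS}
	\sum_{v\in\Lambda}\exp\bigl(-\pi\vartheta^2\|v\|_2^2\bigr)\leq\frac32,
	\qquad\text{where}\quad\vartheta=10(\log d+2).
\end{equation}
\end{itemize}

\section{Simultaneous square values}\label{sec:det}

In this section we show that the elements $\Phi(z,z_1),\dots,\Phi(z,z_n)$ can all lie in a given square class only for few $z$.
It is essential that the bound contain no factor $C^d$ with $C>1$ independent of $n$.
We achieve this by clustering the points in a single embedding.

\begin{proposition}\label{prop:det}
Let $\delta$ be a weight with $N(\delta)=1$, let $H\geq2$ and $a,b\in\OK^+$, and let $z_1,\dots,z_n\in K^\times$ be distinct, $n\geq1$.
Let $Z$ be the set of $z\in K^\times$ such that
\[
	az^2,\quad a\Phi(z,z_1),\quad\dots,\quad a\Phi(z,z_n)
\]
lie in $\OK$ and have $\delta$-trace at most $H$, and the last $n$ of them lie in $bK^{\times2}$.
Then
\[
	\#Z\leq 8n4^n\,d\log(dH)\,\bigl(12(n+1)H\bigr)^{5nd/2^n}.
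\]
\end{proposition}

\begin{proof}
Put $m=2^n$, $B=12(n+1)H$, and $\eta=\frac14B^{-5nd/m}$.
For $z\in Z$ choose $w_i\in K$ with $bw_i^2=a\Phi(z,z_i)$, and consider the vectors
\[
	y_0=\sqrt{\delta a}\,z,\qquad
	y_i=\sqrt{\delta b}\,w_i,\qquad
	h(z)=\sqrt{y_0^2+\dots+y_n^2},\qquad
	F_I(z)=y_0^{\,n-\#I}\prod_{i\in I}y_i ,
\]
where $I\subset\{1,\dots,n\}$.
By the AM--GM inequality, $N(h(z))\leq((n+1)H)^{d/2}$.

Given distinct $z^{(1)},\dots,z^{(m)}\in Z$, form $D=\det\bigl(F_I(z^{(j)})\bigr)_{I,j}\in\bR^d$.
We have $F_I(z)=\delta^{n/2}\sqrt{c_I}\,f_I(z)$, where $c_I=a^{n-\#I}b^{\#I}$, $f_I(z)\in K$, and $c_If_I(z)^2\in\OK$.
Hence $\delta^{-nm}D^2$ lies in $K$ and is an algebraic integer, so that
\begin{equation}\label{eq:dichotomy}
	D=0\quad\text{or}\quad|N(D)|\geq1 .
\end{equation}

From now on we identify elements of $K$ with their first coordinates, and write $z=\pm e^u$ with $u\in\bR$.
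As $N(y_0^2)\geq1$ and $\|y_0^2\|\leq dH$, the number $u$ lies in a fixed interval of length $\frac d2\log(dH)$.
We can therefore split $Z$ into at most $2^{n+1}d\log(dH)/\eta$ parts, in each of which the signs of $z,w_1,\dots,w_n$ are constant and $u$ varies by at most $\eta$.
It suffices to show that each part has at most $nm$ elements.

On a given part, the first coordinates of $y_0$ and $y_i$ are constant multiples of $e^u$ and of $g_i(u)=\Phi(\pm e^u,z_i)^{1/2}$, respectively.
The zeros of $\Phi(\pm e^u,z_i)$ satisfy $|\operatorname{Im}u|\geq\pi/3$, and so $g_i$ is holomorphic for $|\operatorname{Im}u|<1$.
If $u_0$ is real and $|u-u_0|\leq\frac12$, then $|e^u|\leq3e^{u_0}$ and
\[
	|g_i(u)|^2\leq4\bigl(e^{2u_0}+z_i^2\bigr)\leq8g_i(u_0)^2 .
\]
Suppose that $z^{(1)},\dots,z^{(m)}$ lie in this part, with parameters $u_1,\dots,u_m$.
Let $u_0$ be the parameter of the point for which $h(z^{(j)})_1$ takes its least value $h_0$.
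Then the first coordinate of $F_I$ is a holomorphic function $\varphi_I(u)$, and $|\varphi_I(u)|\leq(3h_0)^n$ for $|u-u_0|\leq\frac12$.
Cauchy's formula on this circle bounds the divided differences:
\[
	\bigl|\varphi_I[u_1,\dots,u_j]\bigr|\leq2\cdot4^{j-1}(3h_0)^n .
\]
Since $D_1=\prod_{i<j}(u_j-u_i)\cdot\det\bigl(\varphi_I[u_1,\dots,u_j]\bigr)_{I,j}$, we obtain
\[
	|D_1|\leq m!\,(2\cdot3^n)^m(4\eta)^{m(m-1)/2}\prod_jh(z^{(j)})_1^n .
\]
In the other coordinates we trivially have $|D_\sigma|\leq m!\prod_jh(z^{(j)})_\sigma^n$.
Therefore
\[
	|N(D)|^{1/m}\leq m^d\cdot2\cdot3^n\,\bigl((n+1)H\bigr)^{nd/2}(4\eta)^{(m-1)/2}\leq B^{nd}(4\eta)^{m/4}<1,
\]
and $D=0$ by~\eqref{eq:dichotomy}.

Consequently, some non-trivial real linear combination of the $\varphi_I$ vanishes on the whole part (this is also true if the part has fewer than $m$ elements).
So all its elements are zeros of a function
\[
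	\sum_I\gamma_I\,x^{n-\#I}\prod_{i\in I}\sqrt{\Phi(x,z_i)}
\]
with $\gamma_I\in\bR$ not all zero.
The $\Phi(x,z_i)$ are distinct monic irreducible polynomials in $\bR[x]$, so their square roots generate an extension of $\bR(x)$ of degree $m$, in which the displayed element is non-zero.
Its norm to $\bR(x)$ is a non-zero polynomial of degree at most $nm$ that vanishes on the part.
\end{proof}

\section{Elements of nearly minimal trace}\label{sec:crowded}

For $0<\kappa\leq1$, let us say that $K$ is \defined{$\kappa$-crowded} if for every $s\in(0,1]$ there is a weight $\delta$ such that at least $e^{\kappa sd}$ elements $\alpha\in\OK^+$ satisfy $\tr(\delta\alpha)\leq e^s\tau(\delta)$.
We first show that this property forces $r$ to be large, and then we verify it in two different ways.

\begin{proposition}\label{prop:crowded}
Let $d$ be large and $\log\rho\leq d^4$.
If $K$ is $\kappa$-crowded with $\kappa\geq(\log d)^{-10}$, then
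\[
	\log r\gg\frac{\kappa^2d}{L^3},\qquad\text{where}\quad L=2+\log\frac{\log\rho}{\kappa}.
\]
\end{proposition}

\begin{proof}
Let $n=\lceil CL\rceil$, $s=\kappa/n^2$, and $A=\kappa s$.
Both $1/\kappa$ and $\log\rho$ are at most $e^{n/C}$, and $n\geq C$.
So we can fix the absolute constant $C\geq10$ large enough to have
\begin{equation}\label{eq:choice}
	402s^2\log\frac1s\leq\frac A{10n}
	\qquad\text{and}\qquad
	\frac{5n}{2^n}\log\bigl(24(n+1)\rho\bigr)\leq\frac A4 .
\end{equation}
Our assumptions give $n\ll\log d$, so $s$ and $A/n$ are bounded below by fixed negative powers of $\log d$.
We will prove that $\log r>Ad/(10n)=\kappa^2d/(10n^3)$. Suppose that this is false.

Take $\delta$ from the definition of crowdedness, scaled so that $N(\delta)=1$, and put $\tau=\tau(\delta)\leq\rho$.
The elements of $\delta$-trace at most $e^s\tau$ are indecomposable.
Hence for some $a\in\OK^+$ the set
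\[
	Y=\bigl\{\,z\in K^\times: az^2\in\OK,\ \tr(\delta az^2)\leq e^s\tau\,\bigr\}
\]
has $M\geq e^{Ad}/r\geq e^{0.9Ad}$ elements.
Let $\cos(z,z')$ be the cosine of the angle between $z,z'\in Y$ with respect to the inner product $\tr(\delta azz')$.
If $\cos(z,z')>4s$, then
\[
	\tr\bigl(\delta a\Phi(z,z')\bigr)<2e^s\tau-4s\tau\leq2\tau,
\]
and so $a\Phi(z,z')$ is indecomposable.

We count such pairs by Welch's argument~\cite{We}.
Let $t=\lceil200s^2d\rceil$, so that $t\leq201s^2d\leq d$.
The positive semidefinite matrix $\bigl(\cos(z,z')^t\bigr)_{z,z'\in Y}$ has trace $M$ and rank at most $W=\binom{d+t-1}t\leq(6d/t)^t$.
Therefore
\[
	\sum_{z,z'\in Y}\cos(z,z')^{2t}\geq\frac{M^2}W .
\]
As $(4s)^{2t}W\leq\frac12$ and $Y=-Y$, at least $M^2/(4W)$ ordered pairs satisfy $\cos(z,z')>4s$.
Moreover, $\log W\leq2t\log(1/s)\leq Ad/(10n)$ by~\eqref{eq:choice}.

Thus there is $b\in\OK^+$ such that at least $qM^2$ pairs satisfy both $\cos(z,z')>4s$ and $a\Phi(z,z')\in bK^{\times2}$, where
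\[
	q=\frac1{4Wr}\geq e^{-Ad/(4n)}.
\]
Call such $z$ and $z'$ neighbours.
Since $qM\geq2n$, convexity shows that there are at least $M\binom{qM}n\geq M(q/2)^n\binom Mn$ ways of choosing $z\in Y$ together with a set of $n$ of its neighbours.
So some distinct $z_1,\dots,z_n\in Y$ have at least $M(q/2)^n\geq e^{Ad/2}$ common neighbours.
On the other hand, Proposition~\ref{prop:det} with $H=2\rho$ and~\eqref{eq:choice} bound their number by $d^{O(1)}e^{Ad/4}$.
This is a contradiction for large $d$.
\end{proof}

To prove that a field is crowded, it is enough to find a family of weights in which no single element is minimal too often.

\begin{lemma}\label{lem:BM}
Let $\delta$ be a weight, $T\geq1$, $0<\varepsilon\leq1$, and let $f\colon[0,\infty)\to\bR$ be non-decreasing and $1$-Lipschitz.
For $x\in[0,\infty)^d$ put $\delta_x=\delta e^{-Tf(x)}$.
Suppose that for every $\alpha\in\OK^+$ the set
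\[
	R_\alpha=\bigl\{\,x\in[0,1]^d:\tr(\delta_x\alpha)=\tau(\delta_x)\,\bigr\}
\]
has volume at most $e^{-\varepsilon d}$.
Then $K$ is $\varepsilon/(4T)$-crowded.
\end{lemma}

\begin{proof}
The sets $R_\alpha$ are compact, finitely many of them are non-empty, and they cover $[0,1]^d$.
Let $s\in(0,1]$ and $h=s/T$, and put $R'_\alpha=R_\alpha+[0,h]^d\subset[0,1+h]^d$.
For non-empty $R_\alpha$, the Brunn--Minkowski inequality gives
\[
	\vol R'_\alpha\geq\bigl((\vol R_\alpha)^{1/d}+h\bigr)^d\geq(1+he^\varepsilon)^d\vol R_\alpha .
\]
Summing over $\alpha$, we find a point $x'$ that lies in at least
\[
	\Bigl(\frac{1+he^\varepsilon}{1+h}\Bigr)^d\geq\Bigl(1+\frac{h\varepsilon}2\Bigr)^d\geq e^{h\varepsilon d/4}
\]
of the sets $R'_\alpha$.
For each such $\alpha$ there is $x\in R_\alpha$ with $e^{-s}\delta_x\leq\delta_{x'}\leq\delta_x$ coordinatewise.
Hence $\tr(\delta_{x'}\alpha)\leq\tau(\delta_x)\leq e^s\tau(\delta_{x'})$.
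\end{proof}

\begin{proposition}\label{prop:small}
If $d$ is large and $\log\rho\leq(\log d)^7$, then $K$ is $1/(1000\log\rho)$-crowded.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:BM} with $\delta=1$, $f(x)=x$, $T=250\log\rho$, and $\varepsilon=1$.
For $x\in R_\alpha$ put $u=\log(\delta_x\alpha)=\log\alpha-Tx$ and $\bar u=-T\tr(x)\in[-T,0]$.
Then $\tr(e^{u-\bar u})\leq\rho$, and $\tr(u-\bar u)\geq0$ because $N(\alpha)\geq1$.
By Jensen's inequality,
\[
	\tr|u-\bar u|\leq2\tr\log\bigl(1+e^{u-\bar u}\bigr)\leq2\log(1+\rho).
\]
So $\tr|u-j|\leq1+2\log(1+\rho)\leq5\log\rho$ for some integer $j\in[-T,0]$.
For each $j$, this inequality defines a set of vectors $u$ of volume $(10d\log\rho)^d/d!\leq(10e\log\rho)^d$.
Therefore $\vol R_\alpha\leq(T+1)(e/25)^d\leq e^{-d}$.
\end{proof}

For larger discriminants, we start instead from a stable lattice.

\begin{lemma}\label{lem:stable}
If $d$ is large and $k\leq d/2$, then there is a weight $\delta$ such that
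\begin{enumerate}
\item every translate of the cube $(0,\vartheta^2)^d$ contains a point of $\delta\OK$;
\item $\tr\log(1+\vartheta\delta\alpha)>1/50$ for every $\alpha\in\OK^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda=\delta_0\OK$ be stable, and let $G(x)=\sum_{v\in\Lambda}\exp(-\pi\|v-x\|_2^2/\vartheta^2)$.
Poisson summation and~\eqref{eq:RS} for the dual lattice give $\frac12\vartheta^d\leq G(x)\leq\frac32\vartheta^d$ for all $x$.
Put $u=\vartheta^2/2$ and let $e_\sigma$ be the standard basis vectors.
If $\pm(v-x)_\sigma\geq u$, then $\|v-x\|_2^2\geq\|v-x\mp ue_\sigma\|_2^2+u^2$.
Hence the points $v$ with $\|v-x\|\geq u$ contribute at most $2d\cdot\frac32\vartheta^de^{-\pi\vartheta^2/4}<\frac12\vartheta^d$ to $G(x)$.
So $\Lambda$ meets every translate of the cube in~(a).

Call $v\in\Lambda$ \defined{thin} if $\tr\log(1+\vartheta|v|)\leq1/50$.
Given a thin $v$, let $p\in\bZ^d$ be obtained by rounding the coordinates of $\vartheta v$ towards zero.
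Then $N(1+|p|)\leq e^{d/50}$, and so the number of possible $p$ is at most
\[
	e^{4d/50}\Bigl(\sum_{l\in\bZ}(1+|l|)^{-4}\Bigr)^d\leq e^{0.233d}.
\]
Furthermore,
\[
	\|\vartheta v-p\|_2^2\leq\sum_\sigma\min(1,\vartheta|v_\sigma|)\leq\frac d{50\log2}.
\]
By Poisson summation, the sum in~\eqref{eq:RS} does not increase when $\Lambda$ is translated.
Thus each $p$ comes from at most $\frac32e^{\pi d/(50\log2)}\leq\frac32e^{0.091d}$ thin vectors.
For large $d$, there are therefore fewer than $e^{d/3}<2^{d/2}\leq\#\Gamma$ thin vectors.

Choose a unit $\xi$ whose signature is not that of a thin vector, and put $\delta=\delta_0|\xi|$.
Then $\delta\OK$ is obtained from $\Lambda$ by changing the signs of some coordinates, so (a) holds.
For $\alpha\in\OK^+$, the vector $\delta_0\xi\alpha\in\Lambda$ is not thin, which is~(b).
\end{proof}

\begin{proposition}\label{prop:stable}
If $d$ is large and $r\leq2^{d/2}$, then $K$ is $1/(4000\vartheta^8)$-crowded.
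\end{proposition}

\begin{proof}
We have $k\leq d/2$.
We apply Lemma~\ref{lem:BM} with $\delta$ from Lemma~\ref{lem:stable}, and with
\[
	f(x)=\max\bigl(0,x-\tfrac12\bigr),\qquad T=\vartheta^4,\qquad\varepsilon=\frac1{1000T}.
\]
Let $x\in[0,1]^d$.
By Lemma~\ref{lem:stable}(a), the box $\prod_\sigma(0,\vartheta^2e^{Tf(x_\sigma)})$ contains at least $2^{-d}e^{Td\tr f(x)}$ points of $\delta\OK$.
They give as many elements of $\OK^+$ of $\delta_x$-trace at most $\vartheta^2$; in particular, $\tau(\delta_x)\leq\vartheta^2$.
If $\tau(\delta_x)\geq1/(240\vartheta)$, then Lemma~\ref{lem:packing} with $\lambda=240\vartheta^3$ bounds the number of these elements by $\exp(O(d\vartheta^3\log\vartheta))$.
For large $d$ we conclude that
\begin{equation}\label{eq:drop}
	\tr f(x)\geq\frac1{16}\quad\text{implies}\quad\tau(\delta_x)<\frac1{240\vartheta}.
\end{equation}

Now let $R_\alpha$ be non-empty, so that $\tr(\delta\alpha)\leq e^{T/2}\vartheta^2$.
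Put $X=\min(\log(1+\vartheta\delta\alpha),T)\in[0,T]^d$.
As $\log y-T\leq ye^{-T}$ for $y>0$, Lemma~\ref{lem:stable}(b) gives
\[
	\tr(X)\geq\frac1{50}-\bigl(1+\vartheta^3e^{T/2}\bigr)e^{-T}\geq\frac1{60}.
\]
For every $x$ we have $\vartheta\tr(\delta_x\alpha)\geq S(x)$, where $S(x)=\frac1d\sum_{\sigma:\,x_\sigma\leq1/2}X_\sigma$.
By~\eqref{eq:drop}, each $x\in R_\alpha$ thus satisfies $\tr f(x)<1/16$ or $S(x)<1/240$.

Let $x$ be uniformly distributed in $[0,1]^d$.
Then $\tr f(x)$ and $S(x)$ are averages of $d$ independent random variables with values in $[0,\frac12]$ and $[0,T]$, and their means are $1/8$ and at least $1/120$, respectively.
By Chernoff's inequality, a sum of independent $[0,1]$-valued variables with total mean $E$ is smaller than $E/2$ with probability at most $e^{-E/8}$.
Hence $\vol R_\alpha\leq e^{-d/32}+e^{-d/(960T)}\leq e^{-\varepsilon d}$.
\end{proof}

\section{Fields of large discriminant}\label{sec:large}

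Proposition~\ref{prop:crowded} leaves out the fields with $\log\rho>d^4$.
For them we use the fact that $1$ is an extremely short vector of $\OK$.
We need two lemmas; the first is a quantitative version of the familiar construction of chambers of a hyperplane arrangement from a flag of faces.

\begin{lemma}\label{lem:flag}
Let $V\subset\bR^d$ be a subspace of dimension $j$ that contains $1$, and put $G=(2d)^{3d^2}$.
Then there is a subgroup $\mathcal C\subset\{\pm1\}^d$ of order $2^j$ such that each of its elements is the signature of some $v\in V$ with $\frac12\leq|v_\sigma|\leq2G$ for all $\sigma$.
\end{lemma}

\begin{proof}
By induction on $m\leq j$, we construct vectors $v_1,\dots,v_m\in V$ with non-negative coordinates and a partition of $\{1,\dots,d\}$ into non-empty sets $S_1,\dots,S_m$ such that
\[
	1\leq v_{l,\sigma}\leq(2d)^{3d(m-1)}
	\quad\text{and}\quad
	v_{i,\sigma}\leq\frac{v_{l,\sigma}}{2d}
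	\qquad\text{for $\sigma\in S_l$ and $i\neq l$}.
\]
For $m=j$, the vectors $\pm v_1\pm\dots\pm v_j$ then prove the lemma, with $\mathcal C$ the group of signatures that are constant on each $S_l$.

For $m=1$ take $v_1=1$.
Let $m<j$, and choose $w\in V$ outside the span of $v_1,\dots,v_m$.
The map
\[
	(c_l)_l\longmapsto\Bigl(\min_{\sigma\in S_l}\frac{w_\sigma-\sum_{i\neq l}c_iv_{i,\sigma}}{v_{l,\sigma}}\Bigr)_l
\]
is a contraction of $\bR^m$ in the maximum norm.
For its fixed point, $u=w-\sum c_lv_l$ is non-zero, has non-negative coordinates, and has a zero coordinate in each $S_l$.
Put $p_\sigma=u_\sigma/v_{l,\sigma}$ for $\sigma\in S_l$, and rescale $u$ so that $\max p_\sigma=1$.

Consider the numbers $\lambda=(2d)^{2i-1}$ for $1\leq i\leq d+1$.
For each $\sigma$, at most one of them satisfies $1/(2d)<\lambda p_\sigma<2d$, so we can choose $\lambda$ for which this happens for no $\sigma$.
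We put $v_{m+1}=\lambda u$ and $S_{m+1}=\{\sigma:\lambda p_\sigma\geq2d\}\neq\emptyset$, and remove $S_{m+1}$ from the previous sets.
These remain non-empty, as they retain the zeros of $u$, and the required inequalities hold since $\lambda\leq(2d)^{3d}$.
\end{proof}

The second lemma is due to Cook, Fonlupt, and Schrijver~\cite{CFS} in the case of rational cones, and their proof applies unchanged.

\begin{lemma}\label{lem:CFS}
Every $\alpha\in\OK^+$ can be written as $n_1\beta_1+\dots+n_d\beta_d+\gamma$, where the $\beta_i\preceq\alpha$ are indecomposable, the $n_i$ are non-negative integers, and $\gamma$ is a possibly empty sum of at most $d$ indecomposables.
\end{lemma}

\begin{proof}
Let $\beta_i$ run through the finitely many indecomposables $\preceq\alpha$.
Among all real solutions $c_i\geq0$ of $\sum c_i\beta_i=\alpha$, choose a vertex at which $\sum c_i$ is maximal; it has at most $d$ non-zero entries.
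The integer $\gamma=\alpha-\sum\lfloor c_i\rfloor\beta_i$ is zero or totally positive, so it is a sum of some number $l$ of the $\beta_i$.
By maximality, $l+\sum\lfloor c_i\rfloor\leq\sum c_i$, whence $l\leq d$.
\end{proof}

\begin{proposition}\label{prop:large}
If $d$ is large and $\log\rho\geq d^4$, then $\log r\gg d/\log d$.
\end{proposition}

\begin{proof}
We may assume that $r\leq2^d$, and we will show that $k\gg d/\log d$.
Let $\omega_1=1$, and successively choose $\omega_j\in\OK$ with minimal $\|\omega_j\|=e^{\mu_j}$ outside $V_{j-1}=\bR\omega_1+\dots+\bR\omega_{j-1}$.
Then $0=\mu_1\leq\dots\leq\mu_d$. Put
\[
	j_0=\lfloor d/2\rfloor+1,\qquad\mu=\mu_{j_0},\qquad D_j=\sum_{l\leq j}(\mu_j-\mu_l).
\]
The products $\omega_i\omega_l$ with $i,l\leq j_0$ span $K$.
Otherwise, for some $x\in K^\times$, the non-degenerate form $(y,z)\mapsto\Tr(xyz)$ would vanish on a subspace of dimension greater than $d/2$.
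Hence $\mu_d\leq2\mu$.
Hadamard's inequality gives $\rho\leq de^{2\mu_d}$, and so $\mu\geq d^4/5$.

The main step is to prove that
\begin{equation}\label{eq:D}
	D_j\leq d(\mu_j-\mu_{j-k})+\frac\mu2\qquad\text{for $k<j\leq d$}.
\end{equation}
Let $\mathcal C$ be the group given by Lemma~\ref{lem:flag} for $V_j$.
As a vector space over $\mathbb F_2$, the group $\mathcal C\cap\Gamma$ has dimension at least $j-k$, so it attains all sign patterns on some set $I$ of $j-k$ coordinates.
There is a non-zero $y\in\bR^d$ supported on $I$ and orthogonal to $V_{j-k-1}$.
Choose $s\in\mathcal C\cap\Gamma$ with $s_\sigma y_\sigma\geq0$ for all $\sigma$.
Then no vector of signature $s$ lies in $V_{j-k-1}$.
Let $\xi$ be a unit of signature $s$ and $\delta=|\xi|$.
Then $N(\delta)=1$, and
\begin{equation}\label{eq:empty}
	\|\delta\alpha\|=\|\xi\alpha\|\geq e^{\mu_{j-k}}\qquad\text{for all $\alpha\in\OK^+$}.
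\end{equation}
We now estimate in two ways the number $P$ of $\alpha\in\OK^+$ with $\|\delta\alpha\|\leq Y$, where $Y=17dGe^{\mu_j}\leq e^{3\mu}$.

Take $v\in V_j$ of signature $s$ as in Lemma~\ref{lem:flag}, and write $8de^{\mu_j}v=\sum_{l\leq j}c_l\omega_l$ with $c_l\in\bR$.
There are at least $e^{D_j}$ tuples of integers $n_l$ with $|n_l-c_l|\leq e^{\mu_j-\mu_l}$.
For each of them, $\sum n_l\omega_l$ differs from $8de^{\mu_j}v$ by at most $de^{\mu_j}$ in every coordinate.
So it equals $\xi\alpha$ with $\alpha\in\OK^+$ and $\|\delta\alpha\|\leq Y$. Thus $P\geq e^{D_j}$.

Next, fix $a\in\OK^+$ and consider indecomposables $az^2$ with $\|\delta az^2\|\leq Y$.
The coordinates of $\delta az^2$ lie in $[Y^{1-d},Y]$.
So there are at most $(5d\mu)^d$ possibilities for the signature of $z$ together with the vector $\lfloor\log_2|\sqrt{\delta a}\,z|\rfloor$.
If $z\neq z'$ had the same data, then $0\prec a(z-z')^2\prec az^2$, contradicting indecomposability.
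Hence at most $M=r(5d\mu)^d$ indecomposables $\beta$ satisfy $\|\delta\beta\|\leq Y$.
When $\|\delta\alpha\|\leq Y$, the coefficients in Lemma~\ref{lem:CFS} are at most $Ye^{-\mu_{j-k}}$ by~\eqref{eq:empty}, and so $P\leq(2M)^{2d}(Ye^{-\mu_{j-k}})^d$.
Comparing the two estimates gives
\[
	D_j\leq d(\mu_j-\mu_{j-k})+O\bigl(d^3\log d+d^2\log\mu\bigr),
\]
which proves~\eqref{eq:D} because $\mu\geq d^4/5$.

Finally, let $j_0\leq i$ and $j=i+k+1\leq d$.
Since $i>d/2$, inequality~\eqref{eq:D} gives
\[
	D_j\geq D_i+i(\mu_j-\mu_i)\geq D_i+\frac12\Bigl(D_j-\frac\mu2\Bigr),
	\qquad\text{i.e.,}\qquad
	D_j-\frac\mu2\geq2\Bigl(D_i-\frac\mu2\Bigr).
\]
We have $D_{j_0}\geq\mu_{j_0}-\mu_1=\mu$, while $D_j\leq d\mu_d\leq2d\mu$ for all $j$.
So the number $t=\lfloor(d-j_0)/(k+1)\rfloor$ of available steps satisfies $2^t\leq4d$.
Therefore $k\gg d/\log d$, and the proposition follows from $r\geq2^k$.
\end{proof}

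\section{Square classes and universal forms}\label{sec:main}

We can now put the three ranges of discriminants together.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that every totally real number field $K$ of degree $d\geq3$ and root discriminant $\rho$ satisfies
\[
	\log r(K)\geq c\,\max\biggl(\frac d{(\log d)^{19}},\ \frac d{(\log\rho)^3}\biggr).
\]
\end{theorem}

\begin{proof}
Siegel's theorem~\cite{Si} gives $r\geq2$, so we may assume that $d$ is large.
We may also assume that $r\leq2^{d/2}$.

If $\log\rho\geq d^4$, then the first bound follows from Proposition~\ref{prop:large}.
Otherwise, Proposition~\ref{prop:stable} allows us to apply Proposition~\ref{prop:crowded} with $\kappa\gg(\log d)^{-8}$ and $L\ll\log d$, and we get $\log r\gg d/(\log d)^{19}$.

The second bound follows from the first when $\log\rho>(\log d)^7$.
Otherwise, Proposition~\ref{prop:small} allows us to apply Proposition~\ref{prop:crowded} with $\kappa=1/(1000\log\rho)$, and then $L^3\ll\log\rho$.
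\end{proof}

In particular, this is a lower bound for the number of indecomposables modulo squares of units.
Let us now turn to universal forms.
The upper bound below is the standard construction of a universal form from indecomposables (see~\cite{BK,KY}); we only keep track of the dependence on $d$.

\begin{theorem}\label{thm:diag}
Every totally real number field $K$ of degree $d\geq2$ satisfies
\[
	r(K)\leq(4\rho^2)^d\qquad\text{and}\qquad r(K)\leq\mdiag(K)\leq4(7\rho^2)^d .
\]
Consequently, $\mdiag(K)\geq\exp\bigl(cd/(\log d)^{19}\bigr)$ for $d\geq3$.
For fields of degree $d\geq3$ and bounded root discriminant, both $\log r(K)$ and $\log\mdiag(K)$ lie between positive constant multiples of $d$.
Over all totally real fields,
\[
	\liminf_{d\to\infty}\frac{\log\log r(K)}{\log d}=\liminf_{d\to\infty}\frac{\log\log\mdiag(K)}{\log d}=1 .
\]
\end{theorem}

\begin{proof}
If $\sum a_ix_i^2$ with $a_i\in\OK^+$ represents an indecomposable, then only one summand is non-zero.
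Hence $r(K)\leq\mdiag(K)$.

Indecomposables have norm at most $\Delta$ by~\cite[Theorem~5]{KY}, and there are at most $\zeta_K(2)\Delta^2\leq\zeta(2)^d\rho^{2d}$ ideals of such norm.
So modulo squares of units there are at most $(2\zeta(2)\rho^2)^d\leq(3.3\rho^2)^d$ indecomposables $\beta_i$.
Every $\alpha\in\OK^+$ has the form $\sum\beta_i\gamma_i$, where each $\gamma_i$ is a sum of integral squares.

Write $\gamma_i$ as a sum of as many non-zero squares as possible.
If $x\equiv y\pmod 2$ and $x^2\neq y^2$, then $x^2$ and $y^2$ do not both occur, because $x^2+y^2=2\bigl(\frac{x+y}2\bigr)^2+2\bigl(\frac{x-y}2\bigr)^2$.
So at most $2^d$ different squares occur.
Applying Lagrange's four-square theorem to their multiplicities, we see that $\gamma_i$ is a sum of $4\cdot2^d$ squares.
Thus the diagonal form in which each $\beta_i$ is repeated $4\cdot2^d$ times is universal.

The remaining statements follow from Theorem~\ref{thm:main} and from the existence of totally real fields of arbitrarily large degree and bounded root discriminant~\cite{Ma}.
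\end{proof}

Note that the lower bound holds, with the same proof, for orthogonal sums of rank one quadratic lattices that need not be free.

We end with two further applications.
A \defined{criterion set} for a class of totally positive quadratic forms is a set $S\subset\OK^+$ such that every form of the class that represents all elements of $S$ is universal (see~\cite{KKR}).

\begin{corollary}\label{cor:crit}
Let $K$ be a totally real number field of degree $d\geq3$.
\begin{enumerate}
\item Every criterion set for diagonal, for classical, or for all integral forms over $K$ has at least $\exp\bigl(cd/(\log d)^{19}\bigr)$ elements.
\item If a diagonal form with coefficients in a subfield $F$ is universal over $K$, then $d/(\log d)^{19}\ll\log\Delta_F$, where $\Delta_F$ is the discriminant of $F$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) If $S$ is a finite criterion set, then $\sum_{\alpha\in S}\alpha x_\alpha^2$ is universal, so $\#S\geq\mdiag(K)$.

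(b) Every coefficient of the form is a sum of indecomposables of $F$.
Hence every indecomposable of $K$ is an indecomposable of $F$ times a square.
So $r(K)\leq r(F)\leq\Delta_F^4$ by Theorem~\ref{thm:diag}, and we apply Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{KKOY}

\bibitem[BK]{BK}
V.~Blomer and V.~Kala, \emph{On the rank of universal quadratic forms over real quadratic fields}, Doc. Math. \textbf{23} (2018), 15--34.

\bibitem[BP]{BP}
E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem[CFS]{CFS}
W.~Cook, J.~Fonlupt, and A.~Schrijver, \emph{An integer analogue of Carath\'eodory's theorem}, J. Combin. Theory Ser.~B \textbf{40} (1986), 63--70.

\bibitem[DS]{DS}
A.~Dress and R.~Scharlau, \emph{Indecomposable totally positive numbers in real quadratic orders}, J. Number Theory \textbf{14} (1982), 292--306.

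\bibitem[HK]{HK}
T.~Hejda and V.~Kala, \emph{Additive structure of totally positive quadratic integers}, Manuscripta Math. \textbf{163} (2020), 263--278.

\bibitem[Ka]{Ka}
V.~Kala, \emph{Universal quadratic forms and indecomposables in number fields: a survey}, arXiv:2301.13222.

\bibitem[KKOY]{KKOY}
V.~Kala, S.~D. Kominers, M.~Oller, and P.~Yatsyna, \emph{Kitaoka's Conjecture on universal quadratic forms is true}, arXiv:2611.37744.

\bibitem[KKR]{KKR}
V.~Kala, J.~Kr\'asensk\'y, and G.~Romeo, \emph{Universality criterion sets for quadratic forms over number fields}, Adv. Math.

\bibitem[KR]{KR}
V.~Kala and R.~Roy, \emph{The addition on totally positive integers uniquely determines the totally real number field}, arXiv:2609.09346.

\bibitem[KY]{KY}
V.~Kala and P.~Yatsyna, \emph{On Kitaoka's conjecture and lifting problem for universal quadratic forms}, Bull. Lond. Math. Soc. \textbf{55} (2023), 854--864.

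\bibitem[Ki]{Ki}
B.~M. Kim, \emph{Universal octonary diagonal forms over some real quadratic fields}, Comment. Math. Helv. \textbf{75} (2000), 410--414.

\bibitem[Ma]{Ma}
J.~Martinet, \emph{Tours de corps de classes et estimations de discriminants}, Invent. Math. \textbf{44} (1978), 65--73.

\bibitem[RS]{RS}
O.~Regev and N.~Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of Math. (2) \textbf{199} (2024), 1--49.

\bibitem[SW]{SW}
U.~Shapira and B.~Weiss, \emph{Stable lattices and the diagonal group}, J. Eur. Math. Soc. \textbf{18} (2016), 1753--1767.

\bibitem[Si]{Si}
C.~L. Siegel, \emph{Sums of $m$th powers of algebraic integers}, Ann. of Math. (2) \textbf{46} (1945), 313--339.

\bibitem[We]{We}
L.~R. Welch, \emph{Lower bounds on the maximum cross correlation of signals}, IEEE Trans. Inform. Theory \textbf{20} (1974), 397--399.

\bibitem[Ya]{Ya}
P.~Yatsyna, \emph{Universal quadratic forms have unbounded rank in every degree}, arXiv:2611.39917.

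\end{thebibliography}

\end{document}
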